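\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\ls}{\lesssim}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[1]{\par\smallskip{\bf Step #1.}}
\newcommand{\fin}{\hfill$\Box$\par\medskip}

\begin{document}
\title{\bf Partial Regularity for Stationary Solutions to Semilinear Equations: the Sharp Growth Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every dimension $n\ge3$ we construct stationary $W^{1,2}$ solutions of $-\Delta u=f(u)$, with $f$ analytic, increasing and convex, which are unbounded in every ball. For super-critical $f$, such solutions occur exactly when the growth allowed exceeds $u^{(n+1)/(n-3)}$ if $n\ge4$, and $e^{Cu^2}$ if $n=3$.
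\end{abstract}

\section{Introduction}

The regularity of finite energy solutions of
\begin{equation}\label{eq}
-\Delta u=f(u)\quad\text{in }\Omega\subset\R^n,\qquad n\ge3,
\end{equation}
depends first of all on the growth of $f$. Up to the critical growth $u^{(n+2)/(n-2)}$ they are smooth. Beyond it singularities appear, and one asks how many. For a super-critical problem the equation alone may give no bound, as the everywhere discontinuous harmonic maps of Rivi\`ere \cite{R} show.

The usual remedy is to require criticality under variations of the domain as well. We consider smooth $f:(0,\infty)\to[0,\infty)$, bounded near $0$, and set $F(s)=\int_0^sf$. We call $f$ {\em super-critical} if
\begin{equation}\label{AR}
\theta F(s)\le sf(s)+C\quad\text{for some }\theta>\tfrac{2n}{n-2}\text{ and all }s>0 .
\end{equation}

\begin{Definition}
A positive $u\in W^{1,2}(\Omega)$ with $f(u),F(u)\in L^1_{loc}$ is a stationary solution if it solves (\ref{eq}) in distributions and, for all $X\in C_c^\infty(\Omega,\R^n)$,
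\begin{equation}\label{stat}
\int_\Omega\Big[\partial_iu\,\partial_ju\,\partial_iX^j-\big(\tfrac12|\nabla u|^2-F(u)\big)\dv X\Big]dx=0 .
\end{equation}
The set of points near which $u$ is not smooth is denoted $\Sing u$.
\end{Definition}

For $f(u)=u^p$, as for harmonic maps \cite{E}, stationarity gives a monotonicity formula, and Pacard \cite{P} deduced that $\dim\Sing u\le n-2\frac{p+1}{p-1}$. Da Lio \cite{DL} proposed to do without such a formula. Using the slicing technique of Lin and Rivi\`ere \cite{LR}, she proved $\dim\Sing u\le1$ for $f(u)=e^u$ and $n=3$; see also \cite{DH}. Fu, Wang, Wang and Wu \cite{FWWW} recently obtained $\mathcal H^{n-2}(\Sing u)=0$ for $e^u$ in all dimensions. For {\em stable} solutions, Figalli and Franceschini \cite{FF} developed a partial regularity theory for general increasing convex $f$, again with no monotonicity formula.

These results raise the question whether stationarity itself implies partial regularity. We show that it does not, and we find the growth at which it ceases to do so. For $n\ge4$ put $p_*=\frac{n+1}{n-3}$.

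\begin{Theorem}\label{main}
Let $n\ge3$, let $\Omega$ be a bounded open set, and let $\omega:[1,\infty)\to[1,\infty)$ tend to infinity, however slowly. There is a real analytic, increasing, convex, super-critical $f$ with
$$f(s)\le\omega(s)s^{p_*}\ \text{ if }n\ge4,\qquad f(s)\le e^{\omega(s)s^2}\ \text{ if }n=3\qquad(s\ge1),$$
such that (\ref{eq}) has a stationary solution which is essentially unbounded in every ball of $\Omega$. In particular $\Sing u=\Omega$.
\end{Theorem}

Pacard's theorem fails even for nonlinearities lying between two multiples of a pure power. By a cylinder we mean a set $\cC=B\times(-L,L)$, where $B\subset\R^{n-1}$ is a ball.

\begin{Theorem}\label{power}
Let $n\ge4$ and $p>p_*$. There is an increasing, convex, super-critical $f(s)=s^pa(\log s)$, with $a$ positive, periodic and analytic, with the following property. Every positive solution which is smooth near the closure of a cylinder $\cC$ is a limit in $W^{1,2}(\cC)$ of stationary solutions that are essentially unbounded in every ball of $\cC$. These are in turn strong limits of smooth solutions.
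\end{Theorem}

This $f$ admits smooth positive solutions on all of $\R^n$. Neither theorem can be extended to slower growth.

\begin{Theorem}\label{reg}
Let $f$ be super-critical and let $u$ be a stationary solution.

(i) If $n\ge4$ and $f(s)\le C(1+s)^p$ with $\frac{n+2}{n-2}<p\le p_*$, then $\mathcal H^{n-2\frac{p+1}{p-1}}(\Sing u)=0$.

(ii) If $n=3$ and $f(s)\le Ce^{Cs^2}$, then $\mathcal H^1(\Sing u)=0$.
\end{Theorem}

Thus the singular set is $\mathcal H^1$-null up to the growth that is critical in dimension $n-1$, and can be the whole domain immediately beyond it. Theorem \ref{reg} is proved by adapting the slicing method of \cite{LR,DL}. The examples are local: no boundary condition is imposed.

The main work is the construction. Our nonlinearities admit radial solutions in $\R^{n-1}$ of large height and small energy. Extended along a line, they become thin filaments. We show that such a filament can be inserted into an {\em arbitrary} smooth solution, which bends it only slightly, and we repeat this along a dense family of lines.

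The role of $p_*$ in concentration along curves was found by del Pino, Musso and Pacard \cite{DMP}. Constructions of this kind meet a resonance caused by the negative eigenvalue of the profile \cite{MM,DMP}. We avoid it by taking the axial variable in a complex rhombus. Inverting oscillatory operators on complex domains with corners is a device from the theory of exponentially small splitting (see \cite{BFGS}), and expansions in exponentials on polygons go back to Leont'ev \cite{Le}. Everywhere singular solutions of $-\Delta u=u^p$ with $p$ near $\frac n{n-2}$ were built by Chen and Lin \cite{CL}; they have infinite energy.

\section{Preliminary Estimates for the Filaments}

We write $d=n-1$, $x=(y,z)\in\R^d\times\R$ and $\langle y\rangle=1+|y|$. The symbols $\|\cdot\|_2$ and $\langle\cdot,\cdot\rangle$ denote the norm and the bilinear pairing of $L^2(\R^d)$. A solution of $-\Delta U=b(U)$ in $\R^d$ is {\em nondegenerate} if the $\partial_iU$ span all solutions of $-\Delta\phi=b'(U)\phi$ with $\nabla\phi\in L^2$ and, when $d\ge3$, $\phi/|y|\in L^2$. Fix $q\in(\frac{n+2}{n-2},p_*)$ if $d\ge3$, and $q=6$ if $d=2$.

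\begin{Lemma}\label{prof}
(i) Let $d\ge3$. For all large $N$, the function
$$b(s)=\big((1+s^N)^{1/N}-1\big)^q$$
admits a nondegenerate radial solution $U\approx\langle y\rangle^{2-d}$. So does every $C^1$ function $\tilde b\ge0$ with $\tilde b(0)=0$ which is close to $b$ in the norm $\|b\|_\sharp=\sup_{0<s\le s_0}s^{-3/(d-2)}|b'(s)|$, where $s_0=s_0(d,q)$. The solution depends continuously on $\tilde b$ in the norm $\sup\langle y\rangle^{d-2}|U|$.

(ii) Let $d=2$. For suitable $c,\nu>0$, the function
$$b(s)=c\int_0^\infty x^6e^{-(s-x)^2/\nu}dx$$
admits a nondegenerate radial solution $U=-\log|y|+c_0+O(|y|^{-\infty})$. The linearized equation has a radial solution $Z_0=\log|y|+c_1+O(|y|^{-\infty})$.
\end{Lemma}
{\bf Proof.} Only radial modes can cause degeneracy. Indeed $\psi=-U'>0$ solves the equation of the first spherical harmonics, and $\psi\approx r^{1-d}$ at infinity. If $\phi$ is the regular solution of a higher mode, positive near $0$, then $r^{d-1}(\phi'\psi-\phi\psi')$ is positive and increasing. Hence $\phi\gtrsim r$ at infinity.

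Let $\vartheta$ be the radial solution of $-\Delta\vartheta=(\vartheta^+)^q$ with $\vartheta(0)=1$. As $q$ is sub-critical in $\R^d$, it has a zero, beyond which it is harmonic. The solutions $\vartheta_\alpha=\alpha\vartheta(\alpha^{(q-1)/2}\cdot)$ satisfy $\vartheta_\alpha\to-c'\alpha$ if $d\ge3$, and $r\vartheta_\alpha'\to-c'\alpha$ if $d=2$, with $c'>0$. So $\partial_\alpha\vartheta_\alpha$ has a nonzero limit if $d\ge3$, and grows logarithmically if $d=2$.

(i) The function $U_0=1+\vartheta_{1/c'}\approx\langle y\rangle^{2-d}$ is a solution for $b_0=((s-1)^+)^q$. Take $s_0=U_0(0)+1$. On radial continuous functions with norm $\sup\langle y\rangle^{d-2}|U|$, the map $U\mapsto U-(-\Delta)^{-1}\tilde b(U)$ is $C^1$ near $U_0$ and depends continuously on $\tilde b$. Its derivative at $(U_0,b_0)$ is an injective compact perturbation of the identity. Since $\|b-b_0\|_\sharp\to0$ as $N\to\infty$, the implicit function theorem applies. The derivative stays invertible, which excludes radial degeneracy.

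(ii) Normalize $c$ so that $b\to(s^+)^6$ in $C^1_{loc}$ as $\nu\to0$, and take $U(0)=1$. Then $U\to\vartheta$ locally, and $-rU'$ is increasing. By the Gaussian decay of $b'$ we get $b'(U)\to6(\vartheta^+)^5$ in $L^1(\log(2+|y|)dy)$. The logarithmic growth of the radial linearized solution therefore persists for small $\nu$. Finally, replacing $b(s)$ by $b(as)/a$ normalizes the coefficient of $\log|y|$ in $U$.\fin

In both cases $b$ is increasing and convex. For $d\ge3$ it is holomorphic in the sector $\Sigma=\{|\arg s|<\pi/4N\}$, where $|b(s)|\ls\min(|s|^{Nq},|s|^q)$, and $sb'\ge qb$ on $(0,\infty)$. For $d=2$ it is entire, and for real $s,s'$
\begin{equation}\label{b2}
|b(s+is')|\ls(1+s^+)^6e^{(s'^2-(s^-)^2)/\nu},\qquad 6b(s)\le(s^++C)b'(s).
\end{equation}
For the last inequality, let $b_j$ be the integral with $x^j$ in place of $x^6$. Use $b_6'=6b_5$ and $b_6=sb_5+\frac52\nu b_4$ for $s\ge-1$, and $b_6'\ge-2sb_6/\nu$ for $s\le-1$.

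We use three families $f_\e$, with $\e\to0$.
\begin{itemize}
\item[(A)] $d\ge3$, $p=p_*$, $Nq\ge p+1$, and $\lambda>0$ is fixed:
$$f_\e(s)=f_0(s)+\lambda M^pb(s/M),\qquad\e^{-2}=\lambda M^{p-1}.$$
\item[(B)] $d\ge3$, $p>p_*$, $Nq\ge p+1$, and $T$ is large and fixed:
$$f_\e(s)=f_0(s)=\sum_{j\in\mathbb Z}T^{jp}b(T^{-j}s),\qquad M\in T^{\mathbb N},\quad\e^{-2}=M^{p-1}.$$
\item[(C)] $d=2$, $\delta>0$ is fixed, $t=\log\frac1\e$, $m=\delta/\sqrt t$, $M=mt$:
$$f_\e=f_0+\hat f,\qquad\hat f(s)=m\e^{-2}b\big((s-M)/m\big).$$
\end{itemize}
In (A) and (C), $f_0$ is a fixed finite, possibly empty, sum of terms of the same type as $f_\e-f_0$.

For $d\ge3$ put $b_\e(s)=\e^2M^{-1}f_\e(Ms)$. In (A) we have $|b_\e'-b'|\ls\min(s^{p-1},M^{q-p}s^{q-1})$, so $\|b_\e-b\|_\sharp\to0$. In (B) we have $b_\e=f_0$ and $\|f_0-b\|_\sharp\ls T^{p-Nq}+T^{p_*-p}$. In both cases Lemma \ref{prof} gives solutions $U_\e$ for $b_\e$ which converge to a nondegenerate $U$. Moreover $|f_\e(s)|\ls|s|^p$ in $\Sigma$.

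Theorems \ref{main} and \ref{power} will follow from the next statement.

\begin{Theorem}[Insertion of a filament]\label{ins}
Let $h>0$ be a smooth solution of $-\Delta h=f_0(h)$ near the closure of $\cC=B\times(-L,L)$, and let $x_0\in\cC$. For small $\e$ there are smooth positive solutions of $-\Delta u_\e=f_\e(u_\e)$ in $\cC$, and points $x_\e\to x_0$, such that $u_\e(x_\e)\to\infty$ and
$$\limsup_{\e\to0}\|u_\e-h\|^2_{W^{1,2}(\cC)}\le2Le_0.$$
Here $e_0=\lambda^{1-d/2}\|\nabla U\|_2^2$ in (A), $e_0=0$ in (B), and $e_0=2\pi\delta^2$ in (C).
\end{Theorem}

Until this is proved, constants may depend on $h,f_0,\lambda,\delta,\cC,x_0$, but not on $\e$. We assume that $x_0$ lies on $\{y=0\}$. Choose $L_1>L$ and a cut-off $\eta(y)$, equal to $1$ on $B$, such that $h$ is a positive solution, hence analytic, near $\supp\eta\times[-L_1,L_1]$. Let $\chi(y)$ be a radial cut-off, equal to $1$ on $B_{r_0}$ and supported in $B_{2r_0}\subset B$. Put $\chi_s=\chi(4s\,\cdot)$.

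We measure functions of $y$ at the scale $\rho=(\e^2+|y|^2)^{1/2}(1+|y|^2)^{-1/2}$. With $k=d+3$, set
$$[g](y)=\|g(y+\rho(y)\,\cdot)\|_{H^k(B_{1/4})},\qquad\|g\|=\|[g]\|_2\approx\sum_{|\alpha|\le k}\|\rho^{|\alpha|}\partial^\alpha g\|_2 .$$
The quantity $[g]$ behaves like an absolute value:
$$|g|\ls[g]\ls\rho^{-d/2}\|g\|,\qquad[gg']\ls[g][g'],\qquad\|g\|+\sup[g]\ls\|g\|_{H^k}.$$
Likewise $[\Psi(g)]\ls\sup|\Psi|$ if $[g]\ls R$ and $\Psi$ is holomorphic in the $R$-neighbourhood of the values of $g$ on the ball concerned.

Define
$$\begin{array}{lllll}
d\ge3:&W=MU_\e(y/\e),&V=f_\e'(W),&\varpi=\rho^{-1},&m=M\e^{d-2},\\[1mm]
d=2:&W=M+mU(y/\e),&V=\hat f'(W),&\varpi=\rho^{-1/2}+\e\rho^{-2},&
\end{array}$$
and in both cases
$$w=\chi W,\quad Z=\nabla_yw,\quad H=-\Delta_y-V,\quad\cL=H-\partial_z^2,\quad V_0=\eta f_0'(h).$$
Put $\Theta=m\rho^{1-d}$ and $\sigma=m\e^{1-d/2}$. Put $\tau=\sigma$ if $d\ge3$, and $\tau=\delta$ if $d=2$. Thus $\sigma^2$ measures the energy of the core $|y|\ls\e$, and $\tau^2$ the total energy. Lemma \ref{prof} and elliptic estimates give $\|Z\|_2^2\to e_0$ and
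\begin{equation}\label{W}
[Z]+\rho[\nabla Z]\ls\Theta,\quad\|Z\|_2\approx\tau,\quad\|w\|_2=o(\tau),\quad[V]\ls\frac{\e^2}{(\e+|y|)^4}\ls\varpi^2 .
\end{equation}
Also $HZ=O(m)$, and $HZ=0$ on $B_{r_0}$. Let $\Xi=\chi_{2/\e}Z/\int\chi_{2/\e}Z_1^2$, so that $\langle\Xi_i,Z_j\rangle=\delta_{ij}$ and $\|\Xi\|\ls1/\sigma$.

Finally let $\Upsilon=1$ if $d\ge3$, and $\Upsilon=1+\chi\,(t^{-1}Z_0(y/\e)-1)$ if $d=2$. In the latter case $m^2\approx1/t$, $[V]\ls\e^{-2}\langle y/\e\rangle^{-j}$ for all $j$, and
\begin{equation}\label{Ups}
[w]\ls m\log\tfrac e\rho,\quad[\Upsilon]\ls m^2\log\tfrac{e\rho}\e,\quad[1-\Upsilon]\ls m^2\log\tfrac e\rho,\quad[\nabla\Upsilon]\ls\tfrac{m^2}\rho,\quad\|H\Upsilon\|\ls m^2.
\end{equation}

\subsection{Estimates in the axial variable}

Let $D\subset\C$ be the open rhombus with vertices $\pm L,\pm i\beta$, where $\beta>0$ will be small. Set
$$e_\zeta(z)=e^{\zeta z}\big/\max_{\overline D}|e^{\zeta\,\cdot}|,\qquad\Lambda=\{\zeta:\ L|\mathrm{Re}\,\zeta|=\beta|\mathrm{Im}\,\zeta|,\ |\zeta|\ge1\}.$$
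The essential point is that $|\mathrm{Im}\,\zeta^2|\gtrsim|\zeta|^2$ on $\Lambda$.

For a complex Banach space $X$, let $\cA(X)$ consist of the functions
$$g(z)=\int e_{\zeta(s)}(z)\,x(s)\,d\nu(s),\qquad z\in\overline D,$$
where $\nu$ is a measure on some parameter space, $\zeta$ is measurable and $x$ is Bochner integrable. The norm is the infimum of $\int\|x\|d\nu$ over all representations. This is a Banach space of functions continuous on $\overline D$ and holomorphic in $D$.

\begin{Lemma}\label{alg}
Let $D'$ be a neighbourhood of $\overline D$.

(i) If $g:D'\to X$ is holomorphic, then $\|g\|_{\cA(X)}\ls\sup\|g\|_X$.

(ii) Every $g\in\cA(X)$ has a representation with all $\zeta(s)\in\Lambda$ and $\int\|x\|d\nu\ls\|g\|_{\cA(X)}$.

(iii) Let $\Psi:D'\times\{\|\xi\|_X<6r\}\to Y$ be holomorphic and bounded by $A$. On the ball of radius $r$ of $\cA(X)$, the map $\xi\mapsto\Psi(\cdot,\xi(\cdot))\in\cA(Y)$ is bounded by $CA$ and is $CA/r$-Lipschitz.

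The constants depend only on $D$ and $D'$.
\end{Lemma}
{\bf Proof.} (i) Use Cauchy's formula on a slightly larger rhombus. For $z'$ on one of its sides write $(z'-z)^{-1}=a\int_0^\infty e^{-sa(z'-z)}ds$, where $|a|=1$ and $\mathrm{Re}\,a(z'-z)\ge c>0$ on $\overline D$.

(ii) The four rays containing $\Lambda$ cut the plane into sectors. In each of them $e_\zeta(z)$ is a unimodular multiple of $e^{\zeta(z-a)}$, for a fixed vertex $a$. This function is bounded and holomorphic in $\zeta$, so it equals its average over the two boundary rays with respect to harmonic measure. This moves all frequencies to the rays at no cost.

The $e_\zeta$ with $\zeta\in\Lambda$ span a dense subspace of the entire functions. By (i) and compactness, each $e_\zeta$ with $|\zeta|\le1$ is within $1/2$, in $\cA(\C)$, of a finite combination of them with uniformly bounded sum of coefficients. Repeat both operations on the remainder and sum the geometric series.

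(iii) Since $e_\zeta e_{\zeta'}=ce_{\zeta+\zeta'}$ with $0<c\le1$, multilinear maps act on the spaces $\cA$ without increase of norm. The $j$-th Taylor coefficient of $\Psi(z,\cdot)$ has multilinear norm at most $A(e/6r)^j$, by Cauchy's estimate and polarization. Apply (i) to these coefficients and sum.\fin

\begin{Lemma}\label{out}
Let $D_0$ be a small complex neighbourhood of $[-L_1,L_1]$. There are a neighbourhood $D_1$ of $[-L,L]$ and a real linear solution operator $g\mapsto\psi$ for
\begin{equation}\label{outer}
-\Delta\psi-V_0\psi=g
\end{equation}
which, for each $j\ge0$, is continuous from bounded holomorphic maps $D_0\to H^j(\R^d)$ to bounded holomorphic maps $D_1\to H^{j+2}(\R^d)$.

If $\overline D\subset D_1$, then for each $g\in\cA(H^k)$ equation (\ref{outer}) has a solution with $\|\psi\|_{\cA(H^{k+2})}+\|\psi_z\|_{\cA(H^{k+1})}\ls\|g\|_{\cA(H^k)}$.
\end{Lemma}
{\bf Proof.} The Dirichlet problem for (\ref{outer}) in $\R^d\times(-L_1,L_1)$ is self-adjoint and Fredholm. Fix $L_2\in(L,L_1)$. By unique continuation, no nonzero element of its kernel vanishes on $\{z>L_2\}$. So we can modify $g$ linearly on that set to make the problem solvable. We obtain a solution for $|z|<L_2$.

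We now argue as in \cite{MN}. Given $l\ge1$, let $s=(L_2-L)/2l$, and let $a_i$ be the $L^2$ norm of $\partial_z^i\psi$ on $\{|z|<L_2-is\}$, for $i\le l$. Caccioppoli's inequality on that slab gives $a_{i+1}\ls s^{-1}a_i+s\|\partial_z^i(V_0\psi+g)\|_{L^2}$. By induction $s^ia_i\le C^{i+1}\sup\|g\|_2$. Taking $i=l$, we see that $\psi$ is holomorphic, with values in $L^2$, in a fixed neighbourhood of $[-L,L]$. The $H^{j+2}$ bounds follow on a smaller one from $-\Delta_y\psi=\psi_{zz}+V_0\psi+g$ and Cauchy's estimates.

For the last claim, expand $g$ in terms $e_\zeta x$ with $\zeta\in\Lambda$. If $|\zeta|\le R$, use the first part. If $|\zeta|>R$, take $\psi=e_\zeta(-\Delta_y-\zeta^2)^{-1}x$. This leaves the error $V_0\psi$, of norm at most $CR^{-2}\|x\|_{H^k}$. Choose $R$ large and iterate.\fin

We fix $\beta$ so that $\overline D\subset D_1$.

\subsection{Estimates of the linearized operator}

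The unknowns are a correction $\phi$ and a displacement $\Gamma$, with values in $\C^d$ and supported in $\supp\chi_1$. Let $X$ be the space of quadruples $\xi=(\phi,\phi_z,\Gamma,\Gamma_z)$ of functions of $y$, with norm
$$\|\xi\|_X=\|\nabla\phi\|+\|\varpi\phi\|+\|\Theta\nabla\Gamma\|+\sigma\sup[\nabla\Gamma]+\tau\|\nabla\Gamma\|+\tau\sup[\Gamma].$$
Here $\nabla=(\nabla_y,\partial_z)$. For $\xi\in\cA(X)$ we always require that $\phi_z,\Gamma_z$ be the $z$-derivatives of $\phi,\Gamma$. This defines a closed subspace.

For $\zeta\in\Lambda$ put $s=\min(|\zeta|,1/\e)$ and $\sigma_\zeta=\|\chi_sZ\|_2$. Then $\sigma_\zeta\approx\sigma$ if $d\ge3$, and $\sigma_\zeta\approx\sigma(1+\log\frac1{\e s})^{1/2}$ if $d=2$. In both cases $s\sigma_\zeta\gtrsim\tau$.

\begin{Lemma}\label{res}
Let $\e$ be small, $\zeta\in\Lambda$, and
$$R=\dv_yG+\varpi g+\zeta g'+a\cdot\Xi,\qquad\langle\dv_yG+\varpi g,Z\rangle=0,\qquad a\in\C^d.$$
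The solution of $(H-\zeta^2)\psi=R$ can be written $\psi=\phi-\Gamma\cdot Z$, with $\phi,\Gamma$ linear in $R$ and continuous in $\zeta$, and
$$\|(\phi,\zeta\phi,\Gamma,\zeta\Gamma)\|_X\ls\cD:=\|G\|+\|g\|+\|g'\|+\frac{|a|}{|\zeta|\sigma_\zeta}.$$
\end{Lemma}
{\bf Proof.} The solution exists because $H$ is self-adjoint and $\zeta^2\notin\R$. Put $\gamma=-\langle\psi,\Xi\rangle$, $\Gamma=\chi_s\gamma$ and $\phi=\psi+\Gamma\cdot Z$. Then $\langle\phi,\Xi\rangle=0$ and $\sigma|\gamma|\ls\|\psi\|_2$. Set
$$\mathcal N=\|\nabla_y\phi\|_2+\e^{-1}\|\phi\|_{L^2(B_\e)}+|\zeta|\|\psi\|_2 .$$

\step1 We claim that
\begin{equation}\label{N}
|\zeta|\sigma_\zeta|\gamma|+|\zeta|\|\phi\|_2+\|\varpi\phi\|_2\ls\mathcal N .
\end{equation}
The first term needs an argument only if $d=2$ and $s=|\zeta|$. Then $\chi_sZ$ is the gradient of a radial function with $L^2$ norm $O(m/s)$. Pairing $\psi=\phi-\chi_s\gamma\cdot Z$ with $\chi_sZ$ gives $\sigma_\zeta^2|\gamma|\ls\sigma_\zeta\|\psi\|_2+ms^{-1}\|\nabla_y\phi\|_2$, as required. The second term is controlled by the first, and the third by Hardy's inequality.

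\step2 We show $\mathcal N\ls\cD$. By the orthogonality assumption, $\dv_yG+\varpi g$ has the same pairing with $\bar\psi$ as with $\bar\phi+(1-\chi_s)\bar\gamma\cdot Z$. Moreover
$$\|\nabla((1-\chi_s)Z)\|_2+\|\varpi(1-\chi_s)Z\|_2\ls ms^{d/2}\le\sigma s.$$
Hence $|\langle R,\bar\psi\rangle|\ls\cD\mathcal N$. Taking imaginary parts, we get $|\zeta|^2\|\psi\|_2^2\ls\cD\mathcal N$.

Since $HZ=0$ on $\supp\chi_s$, we have $\|H(\chi_sZ)\|\ls\sigma s^2$. Therefore
\begin{equation}\label{Hphi}
H\phi=R+\zeta g'',\qquad\|g''\|_2\ls|\zeta|\|\psi\|_2\ls(\cD\mathcal N)^{1/2}.
\end{equation}
The term $a\cdot\Xi$ has the form $\varpi g$ if $\e|\zeta|\le1$, and $\zeta g'$ otherwise, with norm $O(\cD)$.

Suppose that $\mathcal N=1$ and $\cD\to0$ along a sequence with $\e\to0$. Testing (\ref{Hphi}) with $\bar\phi$ gives $\|\nabla_y\phi\|_2^2\le\int|V||\phi|^2+o(1)$. By the decay of $V$ in (\ref{W}), Hardy's inequality and Rellich's theorem, a subsequence of $\e^{d/2-1}\phi(\e\,\cdot)$ has a weak limit $\phi_\infty\ne0$. Then $\e|\zeta|$ is bounded, by (\ref{N}). So (\ref{Hphi}) shows that $\phi_\infty$ solves the equation linearized at $U$. It is orthogonal to $\chi_2\nabla U$, which contradicts nondegeneracy.

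\step3 The terms of the $X$-norm involving $\Gamma$ are $O(|\zeta|\sigma_\zeta|\gamma|)=O(\cD)$. It remains to bound the higher derivatives of $\phi$. We have
$$(-\Delta_y-\zeta^2)\phi=R+V\phi+\zeta g''',\qquad\|g'''\|\ls|\zeta|\sigma_\zeta|\gamma|\ls\cD.$$
Apply $\partial^\alpha$ with $1\le|\alpha|=j\le k$, and test with $\rho^{2j}\partial^\alpha\bar\phi$. Recall that $[V]\ls\varpi^2$ and $\rho\varpi\ls1$. The imaginary and real parts give
$$\|\rho^j\nabla_y^{j+1}\phi\|_2+|\zeta|\|\rho^j\nabla_y^j\phi\|_2\ls\cD+\|\varpi\phi\|_2+\sum_{i<j}\|\rho^i\nabla_y^{i+1}\phi\|_2 .$$
Induction on $j$ completes the proof.\fin

We call {\em data} a quadruple $(G,g,P,Q)$ of functions of $z$, where $G=(G_y,G_z)$ is a vector field, $g$ is a function, and $P,Q\in\C^d$. We put $\mu=\langle\dv_yG_y+g,Z\rangle$ and consider the system
\begin{align}
\cL(\phi-\Gamma\cdot Z)-V_0\phi+c\cdot\Xi&=\dv G+g,\label{L1}\\
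K\e c'+c&=\mu-P'-Q,\qquad c(-L)=0.\label{L2}
\end{align}
Here $c:\overline D\to\C^d$ is a multiplier. In the nonlinear problem, conservation of momentum will turn (\ref{L2}) into a homogeneous equation, which forces $c=0$. In the next statement and its proof, norms of functions of $z$ are the corresponding $\cA$-norms.

\begin{Proposition}\label{lin}
For $K\ge1$ and $\e<\e_0(K)$, the system (\ref{L1})--(\ref{L2}) has a solution with $c\in\cA(\C^d)$ and
$$\|\xi\|_X\le CK\big(\|G\|+\|g/\varpi\|+\|Q\|/\tau\big)+\kappa_K\|P\|/\sigma .$$
Here $C$ is independent of $K$ and $\kappa_K\le C$. If $d=2$, then $\kappa_K\to0$ as $K\to\infty$.
\end{Proposition}
{\bf Proof.} \step1 We first omit the term $V_0\phi$. By (\ref{W}), $\e\|\mu\|\ls\sigma(\|G\|+\|g/\varpi\|)$. Write $P+K\e(\mu-Q)=\int e_\zeta x\,d\nu$ with $\zeta\in\Lambda$, and set
$$\tilde P=\int\frac{e_\zeta x}{1+K\e\zeta}\,d\nu+x_0e_{\zeta_0},\qquad\zeta_0=-\frac1{K\e},$$
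with $x_0\in\C^d$ chosen so that $\tilde P(-L)=P(-L)$. Note that $e_{\zeta_0}(-L)=1$. Then $c=(\tilde P-P)/K\e$ solves (\ref{L2}), and $c=\mu-Q-\tilde P'$. Equation (\ref{L1}) becomes
$$\cL(\phi-\Gamma\cdot Z)=(\dv_yG_y+g-\mu\cdot\Xi)+\partial_zG_z+Q\cdot\Xi+\tilde P'\cdot\Xi .$$
We expand $(G,g)$, $Q$ and $\tilde P$ over $\Lambda$ and apply Lemma \ref{res} to each frequency. The bracket is orthogonal to $Z$ frequency by frequency, so the first three terms contribute $C(\|G\|+\|g/\varpi\|+\|Q\|/\tau)$. A term $e_\zeta x$ of $\tilde P$ contributes $C|x|/\sigma_\zeta$. This proves the estimate with $\kappa_K\le C$.

For $d=2$ we have $\sigma/\sigma_\zeta\ls\varphi(\e|\zeta|)$, where $\varphi(a)=(1+\log^+\frac1a)^{-1/2}$. The integral in $\tilde P$ therefore gains the factor $\sup_{a>0}\varphi(a)/(1+Ka)$. We expand $e_{\zeta_0}$ as in Lemma \ref{alg}(ii). By scaling it gains the factor
$$\int\varphi(|\zeta|/K)\,d\pi(\zeta)+\pi\{|\zeta|\le K\e\},$$
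where $\pi$ is harmonic measure seen from $-1$. Both factors tend to $0$ as $K\to\infty$ with $\e\le K^{-2}$.

\step2 Put $\|g\|_*=\|g/\varpi\|+|\langle g,Z\rangle|/\tau\ls\|g\|$. Since $\|V_0\phi\|_*\ls\|\xi\|_X$, it now suffices to solve $\cL(\phi-\Gamma\cdot Z)-V_0\phi=g$ with $\|\xi\|_X\ls\|g\|_*$. This problem does not involve $K$.

Lemma \ref{res} gives $\xi$ with $\cL(\phi-\Gamma\cdot Z)=g$ and $\|\xi\|_X\ls\|g\|_*$. For a small fixed $\kappa$, let $\psi$ solve (\ref{outer}) with right side $g_1=(1-\chi_{1/\kappa})V_0\phi$. Here $\|g_1\|_{H^k}\le C_\kappa\|\xi\|_X$. Adding $\Upsilon\psi$ to $\phi$ costs $C_\kappa\|\xi\|_X$ and leaves the error
$$-\chi_{1/\kappa}V_0\phi+(\Upsilon-1)g_1-2\nabla\Upsilon\cdot\nabla\psi+\psi H\Upsilon .$$
The first term has $*$-norm at most $C\kappa^{1/2}\|\xi\|_X$, because $\varpi\ge\rho^{-1/2}$.

The other terms have $*$-norm $o(1)\|g_1\|_{H^k}$. For $d=2$ this follows from (\ref{Ups}) and $\int|\nabla\Upsilon||Z|\ls m$. For $d\ge3$ only $V\psi$ remains. We have $\|\rho V\psi\|\ls\e^{1/4}\|\rho^{-5/4}\psi\|\ls\e^{1/4}\|\psi\|_{H^k}$. Also $VZ=\nabla(\chi f_\e(W))+O(m)$ and $\int f_\e(W)\ls m$, so $|\langle V\psi,Z\rangle|\ls m\|\psi\|_{C^1}$, and $m=o(\tau)$.

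Choosing $\kappa$ and then $\e$ small, the error is at most $\frac12\|g\|_*$, and we iterate.\fin

\subsection{Estimates of the nonlinear terms}

We look for $u=h+v$, where
\begin{equation}\label{v}
-\Delta v=\mathfrak f(x,v):=\eta\,\big(f_\e(h+v)-f_0(h)\big)\quad\text{in }\R^d\times(-L,L).
\end{equation}
Let $\mathfrak F(x,v)=\int_0^v\mathfrak f(x,s)ds$. We straighten the filament by $\Phi(y,z)=(y+\Gamma(y,z),z)$, and make the ansatz
$$v\circ\Phi=\tilde v:=w+\phi+(\Upsilon-1)(h\circ\Phi-h).$$
Since $h$ is analytic and $\eta=1$ near $\supp\Gamma$, all the expressions below make sense for small complex $\Gamma$.

Identify $\Gamma$ with $(\Gamma,0)$. Let $J=\det\nabla\Phi$ and $A=J(\nabla\Phi)^{-1}(\nabla\Phi)^{-T}$, whose linear part is $A_1=(\dv\Gamma)I-\nabla\Gamma-\nabla\Gamma^T$. Put $\mathbf j=A\nabla\tilde v$. Then (\ref{v}) is equivalent to $E:=-\dv\mathbf j-J\mathfrak f(\Phi,\tilde v)=0$. Set
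$$G=\mathbf j-\nabla w-\nabla\phi-A_1\nabla w,\qquad g=J\mathfrak f(\Phi,\tilde v)+(1+\dv\Gamma)\Delta w-(V+V_0)\phi .$$
We have $\dv(A_1\nabla w)=\dv(\Gamma\Delta w)-\Delta(\Gamma\cdot Z)$, and $\nabla_y\Delta w=-VZ$ on $\supp\Gamma$. Hence
\begin{equation}\label{E}
E=\cL(\phi-\Gamma\cdot Z)-V_0\phi-\dv G-g .
\end{equation}
Next put $S=(1-\Upsilon)\nabla_yh(0,z)$ and $Y=(I+\nabla_y\Gamma)^{-T}\nabla_y\tilde v+S-Z$, and define
\begin{align*}
P&=\int\mathbf j_zY\,dy,\\
Q&=\int\Big[J\mathfrak f(\Phi,\tilde v)S-J(\nabla_y\mathfrak F)(\Phi,\tilde v)-\mathbf j\cdot\nabla S+(\phi-\Gamma\cdot Z)HZ-V_0\phi Z\Big]dy,
\end{align*}
where $\mathbf j_z$ is the last component of $\mathbf j$.

\begin{Lemma}[Conservation of momentum]\label{mom}
For real $z$, $\phi$ and $\Gamma$ we have $\int EY\,dy=\mu-P'-Q$.
\end{Lemma}
{\bf Proof.} The first term of $Y$ is $(\nabla_yv)\circ\Phi$, and $\mathbf j_z=J\,v_z\circ\Phi=\partial_z(\phi-\Gamma\cdot Z)+G_z$. We integrate by parts in $y$, using the original variables in the first line below and (\ref{E}) in the third:
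\begin{align*}
\textstyle\int E\,(\nabla_yv)\circ\Phi&\textstyle=-\partial_z\int\mathbf j_z\,(\nabla_yv)\circ\Phi+\int J\nabla_y\mathfrak F,\\
\textstyle\int ES&\textstyle=-\partial_z\int\mathbf j_zS+\int(\mathbf j\cdot\nabla S-J\mathfrak fS),\\
\textstyle\int EZ&\textstyle=-\partial_z\int\mathbf j_zZ+\int\big((\phi-\Gamma\cdot Z)HZ-V_0\phi Z\big)-\mu .
\end{align*}
Add the first two lines and subtract the third.\fin

We write $\phi=\phi_1+\phi_2$ and $\Gamma=\Gamma_1+\Gamma_2$. From now on the unknown $\xi$ corresponds to $(\phi_2,\Gamma_2)$, while $(\phi_1,\Gamma_1)$ is an explicit first correction. If $d\ge3$ we take
$$\phi_1=0,\quad\Gamma_1=0,\qquad\iota=1/\log M,\quad r=\iota\sqrt m.$$
If $d=2$ we take
$$\phi_1=(\Upsilon-1)h+m\Upsilon\psi_0,\quad\Gamma_1=\chi_1\gamma_1(z),\qquad\iota=(\log t)^{-1/2},\quad r=\iota m.$$
Here, with $\chi_*=\chi_{\log t}$, the function $\psi_0$ is given by Lemma \ref{out} with right side $m^{-1}(1-\chi_*)(V_0w+\Delta w)$, and
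\begin{equation}\label{gam}
\gamma_1''\int\chi_1Z_1^2\,dy=\nabla_yh(0,z)\int\nabla w\cdot\nabla\Upsilon\,dy,\qquad\gamma_1(0)=\gamma_1'(0)=0.
\end{equation}
Equation (\ref{gam}) balances the tension of the filament against the force exerted by $h$.

Let $R_1=\cL(\phi_1-\Gamma_1\cdot Z)-V_0\phi_1$, let $P_0$ be the value of $P$ at $\xi=0$, and put $\hat Q=Q-\langle R_1,Z\rangle+P_0'$. Our data are
$$\mathbf d(z,\xi)=(G,\ g-R_1,\ P-P_0,\ \hat Q).$$
These modifications leave $\mu-P'-Q$ unchanged.

\begin{Proposition}\label{nl}
For $z$ in a fixed neighbourhood of $\overline D$ and $\|\xi\|_X<6r$, the map $\mathbf d$ is holomorphic, and uniformly as $\e\to0$
$$\|G\|+\|(g-R_1)/\varpi\|+|\hat Q|/\tau=o(r).$$
Moreover $|P-P_0|/\sigma$ is $o(r)$ if $d\ge3$, and $O(r)$ if $d=2$.
\end{Proposition}
{\bf Proof.} The bounds below keep all arguments in the domains of holomorphy of $h$ and $f_\e$, so $\mathbf d$ is holomorphic. Derivatives in $z$ of the terms independent of $\xi$ are bounded by Cauchy's estimates, after shrinking the neighbourhood. Since $\langle V_0\phi,Z\rangle=-\langle\nabla_y(V_0\phi),w\rangle$, the last two terms of $Q$ are at most
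\begin{equation}\label{Qlin}
C(m+\|w\|_2)\big(\|\phi\|_{H^1}+\tau\sup|\Gamma|\big).
\end{equation}

\step1 {\em The case $d\ge3$.} Here $\sigma^2=Mm\ls1$ and $W^{p-1}\ls\e^2\rho^{-4}$. On $\supp\eta$ we have $W\approx m\rho^{2-d}$, hence
$$[\phi]\ls\rho^{1-d/2}r\ls\iota W^{1/2},\qquad[\Gamma]+[\nabla\Gamma]\ls r/\sigma=o(1).$$
From $[G]\ls[\nabla\Gamma]([\nabla\Gamma]\Theta+[\nabla\phi])$ we get $\|G\|=o(r)$. Both factors in $P$ have $L^2$ norm $O(r)$, so $P=O(r^2)=o(\sigma r)$.

Put $\rho_1=m^{1/(d-2)}$, the radius at which $W\approx1$. Both $\rho_1$ and $\e/\rho_1$ are $O(M^{-1/(d-2)})$. Where $W\ge1$ we expand $f_\e$ at $W$, using $|f_\e^{(j)}(s)|\ls|s|^{p-j}$ in a smaller sector:
$$[g]\ls W^{p-1}+W^{p-2}[\phi]^2+W^{p-1}[\nabla\Gamma][\phi]+W^p[\nabla\Gamma]^2+[\phi].$$
Thus, on this set,
$$\rho[g]\ls\e^{1/4}\rho^{-5/4}+o(1)\big(\rho^{-1}[\phi]+\Theta[\nabla\Gamma]\big).$$
The first term has $L^2$ norm $O(\sqrt m\,(\e/\rho_1)^{1/4})=o(r)$ there.

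Where $W\le1$ we expand $f_0$ at $h\circ\Phi$, and use that $f_\e-f_0=O(m)$ on bounded subsets of $\Sigma$. This gives
$$\rho[g]\ls\rho W\mathbf 1_{\{|y|\le C\}}+o(1)\rho^{-1}[\phi].$$
The first term has $L^2$ norm $O(\sqrt m\,\rho_1^{1/4})=o(r)$ on $\{W\le1\}$. Hence $\|g/\varpi\|=o(r)$.

Finally, $\nabla_y\mathfrak F$ is $O(W^p)$ where $W\ge1$, and $O(|\tilde v|^2+m|\tilde v|)=O(W+|\phi|^2)$ on the rest of $\supp\eta$. Its integral is $O(m)$, whereas $\tau r=\iota\sqrt M\,m$. The quantity (\ref{Qlin}) is also $o(\tau r)$.

\step2 {\em The case $d=2$: estimates of $G$ and $P$.} Now $\sigma=m$ and $\tau\approx1$. We write $\ell$ for a power of $\log t$ which may change from line to line, so that $\ell m^2=o(r)$.

Lemma \ref{out} gives $\|\psi_0\|_{H^2}\ls1$ and $\|\psi_0\|_{H^{k+2}}\ls\ell$. Equation (\ref{gam}) gives $\gamma_1=O(m)$. With (\ref{Ups}) we obtain
$$\sup[\Gamma]+\sup[\nabla\Gamma_1]+\|\nabla\Gamma\|+\|\Theta\nabla\Gamma\|+\|\phi_1\|_2+\|\nabla\phi_1\|_2\ls m,$$
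$$[\nabla\Gamma_2]\ls\iota,\qquad[\nabla\phi_1]\ls m\Theta+\ell m .$$
The function $\phi_3=(\Upsilon-1)(h\circ\Phi-h)$ satisfies $\|\nabla\phi_3\|\ls m^2$. Since
$$G=(A-I-A_1)\nabla w+(A-I)\nabla\phi+A\nabla\phi_3$$
and $[A-I-A_1]\ls[\nabla\Gamma_1]^2+[\nabla\Gamma_2]^2$, we get $\|G\|\ls\iota r+\ell m^2=o(r)$.

At $\xi=0$ both $\mathbf j_z$ and $Y$ have $L^2$ norm $O(m)$, and they change by $O(r)$ as $\xi$ varies. Hence $|P-P_0|\ls mr$ and $|P_0|+|P_0'|\ls m^2$.

\step3 {\em Estimate of $g-R_1$.} We have $[\phi_2]\ls r$ for $|y|\le\e$ and for $|y|\ge1$. Summing oscillations over dyadic annuli, with the Cauchy--Schwarz inequality, gives
\begin{equation}\label{pt}
[\phi_2]\ls r\big(\log\tfrac{e\rho}\e\big)^{1/2}\ls\iota.
\end{equation}
By the definitions,
$$g-R_1=J\mathfrak f+(1+\dv\Gamma)\Delta w-(V+V_0)\phi_2+\Delta\phi_1+\cL(\Gamma_1\cdot Z).$$
Up to errors of size $O(\ell m^2)$ in the norm $\|\cdot/\varpi\|$, the last term vanishes and $\Delta\phi_1=m\Delta\psi_0-\chi V\Upsilon(h+m\psi_0)$. Put $\hat\phi=\Upsilon(h\circ\Phi+m\psi_0)+\phi_2$, so that $h\circ\Phi+\tilde v=w+\hat\phi$. Using the equation for $\psi_0$, we are left with $I_1+I_2$, where
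\begin{align*}
I_1&=J\eta\hat f(w+\hat\phi)+(\chi_*+\dv\Gamma)\Delta w-V\phi_2-\chi V\Upsilon(h+m\psi_0),\\
I_2&=J\eta\big(f_0(h\circ\Phi+\tilde v)-f_0(h\circ\Phi)\big)-V_0\big((1-\chi_*)w+m\psi_0+\phi_2\big).
\end{align*}

By (\ref{Ups}) and (\ref{pt}), $[\hat\phi]/m\ls\iota\log\frac{e\rho}\e$. On the other hand $(w-M)/m=-\log\frac\rho\e+O(1)$. So (\ref{b2}) shows that $b$ and its derivatives, at all the arguments that occur, are $O((\e/\rho)^j)$ for every $j$. Hence the contribution of $I_1$ outside $\{\chi_*=1\}$ is $O(\e)$. On $\{\chi_*=1\}$,
$$I_1=J\hat f(W+\hat\phi)-(1+\dv\Gamma)\hat f(W)-V\hat\phi+V\Upsilon(h\circ\Phi-h).$$
Taylor's formula gives $[I_1]\ls\iota^2m\,\e^3\rho^{-5}$. Therefore $\|I_1/\varpi\|\ls\iota r$.

For $I_2$, note that $\tilde v=w+m\psi_0+\phi_2+(\Upsilon-1)(h\circ\Phi+m\psi_0)$ has bounded imaginary part, and that $[\tilde v]\ls\ell m\log\frac e\rho+[\phi_2]$. Since $f_0$ grows polynomially in horizontal strips, near $\supp\eta$ we have
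$$[I_2]\ls[\chi_*w]+\big(\log\tfrac e\rho\big)^C\Big(m^2+\big([\tilde v]+[\Gamma]+[\nabla\Gamma]\big)[\tilde v]\Big).$$
The factor $1/\varpi\le\rho^{1/2}$ absorbs the logarithms. Hence $\|I_2/\varpi\|\ls m/\log t+\ell m^2+\iota r=o(r)$.

\step4 {\em Estimate of $\hat Q$.} The quantity (\ref{Qlin}) is $O(m^2)$. In the first two terms of $Q$, the contribution of $f_0$ is $O(\ell m^2)$, since it is quadratic in $(\tilde v,S)$. The contribution of $\hat f$ is
$$\int J\eta\,\hat f(w+\hat\phi)\,\big(S-(\nabla_yh)\circ\Phi\big)\,dy+O(\e)=O(m^2),$$
because $|\hat f(w+\hat\phi)|\ls m\e^3\rho^{-5}$ and the last factor is $O(|\Upsilon|+|y|+m)$. Since $\|\mathbf j-\nabla w\|_2+\|\nabla S\|_2\ls m$, we conclude that
$$Q=\nabla_yh(0,z)\int\nabla w\cdot\nabla\Upsilon\,dy+O(\ell m^2).$$
Arguing as for (\ref{Qlin}), we also find $\langle R_1,Z\rangle=\gamma_1''\int\chi_1Z_1^2\,dy+O(m^2)$. By (\ref{gam}), $\hat Q=O(\ell m^2)=o(r)$.\fin

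\section{Proofs of Theorem \ref{ins} and Theorems \ref{main}--\ref{reg}}

{\bf Proof of Theorem \ref{ins}.}
\step1 Measure data by the right side of the estimate in Proposition \ref{lin}. Choose first $K$ large and then $\e$ small. By Proposition \ref{nl} and Lemma \ref{alg}(iii), the map $\xi\mapsto\mathbf d(\xi)$ is then bounded by $r/4$, and is $\frac12$-Lipschitz, on the ball of radius $r$ of $\cA(X)$.

Let $\xi^0=0$ and let $\xi^1$ solve (\ref{L1})--(\ref{L2}) with data $\mathbf d(0)$. Let $\xi^{j+1}-\xi^j$ solve it with data $\mathbf d(\xi^j)-\mathbf d(\xi^{j-1})$. Replacing each solution by $\frac12(\xi(z)+\overline{\xi(\bar z)})$, we keep it real for real $z$. The sequence converges, and so do the multipliers, which depend linearly and continuously on the data. The limit $(\xi,c)$ solves the system with data $\mathbf d(\xi)$.

\step2 By (\ref{E}) and (\ref{L1}), $E=-c\cdot\Xi$. Lemma \ref{mom} and (\ref{L2}) then give, on $(-L,L)$,
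$$K\e c'+c=-\int(c\cdot\Xi)\,Y\,dy,\qquad c(-L)=0.$$
This is a homogeneous linear system with bounded coefficients. Hence $c=0$ and $E=0$.

\step3 Since $\nabla\Gamma=o(1)$, the map $\Phi$ is a $C^2$ diffeomorphism. So $v=\tilde v\circ\Phi^{-1}$ is a classical solution of (\ref{v}), and $u_\e=h+v$ solves $-\Delta u_\e=f_\e(u_\e)$ in $\cC$.

It is positive, hence smooth. For $d\ge3$ this follows from $|\phi|\ls\iota W^{1/2}$. For $d=2$ it follows from (\ref{Ups}), (\ref{pt}) and $w\ge m\log\frac1\rho-Cm$. At $x_\e=\Phi(x_0)$ we have $u_\e\gtrsim M\to\infty$. Finally $\|\tilde v\|_2+\|\nabla(\tilde v-w)\|_2\to0$ uniformly in $z$, and $\|Z\|_2^2\to e_0$. This gives the energy bound.\fin

{\bf Proof of Theorems \ref{main} and \ref{power}.}
\step1 It suffices to work in a cylinder $\cC\supset\Omega$. Choose cylinders $\cC_0\Supset\cC_1\Supset\cdots\supset\cC$, and a base $(O_j)_{j\ge1}$ of nonempty open subsets of $\cC$. For Theorem \ref{main}, start from $f^0=0$ and $u^0=1$, and use (A) or (C). For Theorem \ref{power}, start from the given solution and use (B), so that $f^j=f_0$ for all $j$.

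Given a solution $u^{j-1}$ for $f^{j-1}$ in $\cC_{j-1}$, apply Theorem \ref{ins} in $\cC_j$ at a point of $O_j$. Choose first $\lambda$ large or $\delta$ small, and then $\e$ small. We obtain $f^j$ and $u^j$, with $u^j>j$ on a ball $B^j\subset O_j$, and with $\|u^j-u^{j-1}\|_{W^{1,2}(\cC_j)}$ as small as we please.

We require this norm to be at most $2^{-j}\alpha$, for a given $\alpha>0$, and the means over $B^1,\dots,B^{j-1}$ to change by at most $2^{-j}$. Then $u^j\to u$ in $W^{1,2}(\cC)$, $\|u-u^0\|_{W^{1,2}}\le\alpha$, and the mean of $u$ over $B^j$ is at least $j-1$. Every ball contains infinitely many $O_j$, so $u$ is essentially unbounded in it. Being nonnegative and superharmonic, $u$ is positive.

\step2 In (B) we have $f(Ts)=T^pf(s)$, so $f$ has the form stated in Theorem \ref{power}. The function $W(y)$ is an entire positive solution.

In (A) the $j$-th added term has modulus at most $C\lambda|s|^{p_*}\min(|s|/M,1)$. For large $M$ it is at most $2^{-j}\omega(s)s^{p_*}$ on $[1,\infty)$, and at most $2^{-j}$ on $\Sigma\cap\{|s|\le j\}$.

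In (C), by (\ref{b2}), $\hat f\to0$ uniformly on $[0,M/2]$ and on compact subsets of $\C$. For $s\ge M/2$ we have $t\le4s^2/\delta^2$, so $\log\hat f(s)\le C_\delta s^2$. Thus, for small $\e$, $\hat f\le2^{-j}e^{\omega(s)s^2}$ on $[1,\infty)$, and $|\hat f|\le2^{-j}$ for $|s|\le j$.

With these choices $f=\lim f^j$ is analytic, increasing and convex, and has the required growth. Each summand satisfies $sf'\ge qf$ for $s\ge1$; in (C) this follows from (\ref{b2}) once $Cm\le1\le M$. Hence (\ref{AR}) holds with $\theta=q+1$.

\step3 Let $\varphi$ be a cut-off in $\cC$ and let $a>0$. Testing the equation gives
$$\int\varphi^2(u^j-a)^+f^j(u^j)\,dx\le C\int_{\cC\cap\{u^j>a\}}\big(|\nabla u^j|^2+|u^j|^2\big)dx.$$
By strong convergence, the right side tends to $0$ as $a\to\infty$, uniformly in $j$. Since $F^j(s)\le sf^j(s)$, the functions $f^j(u^j)$ and $F^j(u^j)$ are locally equi-integrable. They therefore converge in $L^1_{loc}$ to $f(u)$ and $F(u)$. Smooth solutions satisfy (\ref{stat}), so both (\ref{eq}) and (\ref{stat}) pass to the limit.\fin

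We turn to Theorem \ref{reg}, whose proof is independent of Section 2 and of its notation. Let $Q_r=(-r,r)^n$.

\begin{Lemma}\label{dec}
Let $u\in W^{1,2}(Q_1)$ solve $-\Delta u=\mu$, with $0\le\mu\in L^1$. Suppose that (\ref{stat}) holds with $F(u)$ replaced by an integrable function $\mathbf F$ such that
$$0\le\theta'\mathbf F\le u^+\mu+\vartheta^2,\qquad\theta'>\tfrac{2n}{n-2},\quad\vartheta>0.$$
Let $N=\|u\|_{W^{1,2}(Q_1)}+\vartheta$, let $\bar u$ be the mean of $u$ on $B_{1/2}$, and let
$$S=\sum_{i=1}^n\int\big\|\mu\mathbf 1_{Q_{1/2}}\big\|_{H^{-1}(\{x_i=s\})}\,ds.$$
Then $\int_{Q_{1/2}}(u^++\vartheta)\mu\ls N^2$, and for $\kappa\le1/8$
$$\int_{Q_\kappa}\big(|\nabla u|^2+\kappa^{-2}u^2\big)dx\le C\kappa^nN^2+C\kappa^{n-2}\bar u^2+C_\kappa S^2 .$$
\end{Lemma}
{\bf Proof.} The first bound follows by testing with truncations of $u^++\vartheta$ times a cut-off.

\step1 {\em Choice of good slices.} Let $\mu_0=\mu\mathbf 1_{Q_{1/2}}$ and $v=(1-\Delta)^{-1}\mu_0$. Single out any coordinate $z$, and put $\mathsf B=(1-\Delta_y)^{1/2}$. Then
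$$v(z)=\tfrac12\int e^{-|z-s|\mathsf B}\,\mathsf B^{-1}\mu_0(s)\,ds,$$
so $\|v\|_{L^2}\ls S$. The maps taking $\mathsf B^{-1}\mu_0$ to $\mathsf Bv$ and to $v_z$ are bounded on $L^2(\R,L^2)$, by Plancherel's theorem. The derivatives of their kernels have operator norm $O(z^{-2})$. So they are of weak type $(1,1)$ \cite[Ch.~II, \S5]{St}:
$$\big|\{z:\|v(z)\|_2+\|\nabla v(z)\|_2>a\}\big|\ls S/a .$$
Let $v_1\in W_0^{1,2}(Q_{1/2})$ solve $-\Delta v_1=v$, so that $\|v_1\|_{W^{1,2}}\ls S$. Then $h=u-v-v_1$ is harmonic in $Q_{1/2}$, with $|h(0)|\le|\bar u|+CS$ and $|\nabla h|\ls N+S$ in $Q_{1/4}$. Consequently, for a set of $\rho\in(\kappa,2\kappa)$ of positive measure,
$$I:=\kappa\int_{\partial Q_\rho}\big(|\nabla u|^2+\kappa^{-2}u^2\big)\le C\kappa^nN^2+C\kappa^{n-2}\bar u^2+C_\kappa S^2 .$$

\step2 For almost every $\rho$ we may use $x\mathbf 1_{Q_\rho}$ in (\ref{stat}) and $u^+\mathbf 1_{Q_\rho}$ in the equation. Since $\mathbf F\ge0$, this gives
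$$\tfrac{n-2}2\int_{Q_\rho}|\nabla u|^2\le n\int_{Q_\rho}\mathbf F+CI,\qquad\int_{Q_\rho}u^+\mu\le\int_{Q_\rho}|\nabla u|^2+CI .$$
As $n/\theta'<\frac{n-2}2$, we obtain $\int_{Q_\rho}|\nabla u|^2\ls I+\kappa^n\vartheta^2$. Poincar\'e's inequality with boundary term controls $\kappa^{-2}u^2$.\fin

{\bf Proof of Theorem \ref{reg}.} A positive superharmonic function is locally bounded away from $0$, so $u$ is smooth wherever it is locally bounded. We also use the fact that, for $0<\alpha<n$, $r^{-\alpha}\int_{x_0+Q_r}|\nabla u|^2\to0$ at $\mathcal H^\alpha$-almost every $x_0$.

(i) Put $\beta=\frac2{p-1}$ and $u_r=r^\beta u(x_0+r\,\cdot)$. For small $r$, Lemma \ref{dec} applies to $u_r$ with $\vartheta=r^\beta$ and $\theta'=\theta$. Denote the resulting $N$ by $N(r)$.

We have $\mu\ls(u_r+\vartheta)^p$, and so $\int_{Q_{1/2}}\mu^{(p+1)/p}\ls N^2$. Since $p\le p_*$, the space $L^{(p+1)/p}(\R^{n-1})$ embeds in $H^{-1}(\R^{n-1})$. Therefore $S\ls N^{2p/(p+1)}$ and
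$$N(\kappa r)\le C\kappa^\beta N(r)+C_\kappa N(r)^{2p/(p+1)}.$$
Fix $\beta'<\beta$ with $\gamma:=\frac{2p}{p+1}\beta'-\beta>0$. If $N(r)$ is small enough for one $r$, iteration gives $N(s)\ls s^{\beta'}$ for $s\le r$, uniformly for centres near $x_0$. Then $\int_{x+Q_s}f(u)\ls s^{n-2+\gamma}$ for $x$ near $x_0$. Hence the local Newtonian potential of $f(u)$, and with it $u$, is bounded near $x_0$.

Finally, $N(r)\to0$ whenever $r^{2\beta+2-n}\int_{x_0+Q_r}|\nabla u|^2\to0$, by Poincar\'e's inequality on dyadic cubes. Since $n-2-2\beta=n-2\frac{p+1}{p-1}$, this proves (i).

(ii) Let $a(r)$ be the mean of $u$ on $B_{r/2}(x_0)$. Take $u_r=u(x_0+r\,\cdot)-a(r)$, $\mu=r^2f(u)$, $\mathbf F=r^2F(u)$ and $\vartheta=\sqrt r$. Let $\lambda_r=c_1(\log\frac1r)^{1/2}$, with $c_1$ so small that $f,F\le r^{-1/2}$ on $(0,\lambda_r]$ for small $r$. Fix $\theta'\in(6,\theta)$ and put $c_2=1-\theta'/\theta$.

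Suppose that $a(r)\le c_2\lambda_r$. Where $u\le\lambda_r$, both $\mu$ and $\mathbf F$ are at most $r^{3/2}$. Elsewhere $\theta'u\le\theta u_r$ and $\log(1+\mu/r)\ls u_r^2$. So Lemma \ref{dec} applies, with $\bar u=0$. The dual form of Trudinger's inequality reads
$$\|g\|_{H^{-1}(\R^2)}\ls r+\int g\,\log^{1/2}(1+g/r)$$
for $g\ge0$ supported in a unit square. It gives $S\ls r+\int_{Q_{1/2}}u_r^+\mu\ls N^2$. Thus
$$N(\kappa r)\le C\sqrt\kappa\,N(r)+C_\kappa N(r)^2,\qquad|a(\kappa r)-a(r)|\le C_\kappa N(r).$$
Suppose now that $N(r)$ is small and $a(r)+1<c_2\lambda_r$ for one $r$. By induction, $N(\kappa^jr)\le2^{-j}N(r)$ and $a(\kappa^jr)\le a(r)+1$ for all $j$. The same holds for nearby centres, so $u$ is bounded near $x_0$.

Assume that $\mathcal H^1(\Sing u)>0$. Frostman's lemma gives a measure $\nu\ne0$, compactly supported in $\Sing u$, with $\nu(B_s(x))\le s$ for all balls. Then $N(r)\to0$ at $\nu$-almost every point. The convolution of $\nu$ with the normalized indicator of $B_{r/2}$ has Newtonian energy $O(\log\frac1r)$, hence $H^{-1}$ norm $O(\lambda_r)$. Approximating $u$ in $W^{1,2}$ by bounded functions, we get $\int a(r)\,d\nu=o(\lambda_r)$. By Fatou's lemma, $\liminf_{r\to0}a(r)/\lambda_r=0$ at $\nu$-almost every point. So $\nu$-almost every point is regular, a contradiction.\fin

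\end{document}
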